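\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\aff}{\mathrm{aff}}
\newcommand{\dto}{\dashrightarrow}

\title[Zero entropy automorphisms and Chow groups]{Zero entropy automorphisms of projective varieties and their action on Chow groups}
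\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Bloch--Beilinson conjectures predict that a zero entropy automorphism of a smooth complex projective variety $X$ acts quasi-unipotently on the Chow groups of $X$. We prove this for zero-cycles on every $X$. The order of unipotency is at most $\lfloor (n+1)^2/4\rfloor+1$, where $n=\dim X$, and examples show that this bound is optimal for every $n$.

When $X$ is not uniruled or $n\le 3$, we prove the prediction for cycles of all dimensions, as an identity of correspondences. This covers all projective Calabi--Yau and hyperk\"ahler manifolds. The proofs use the recent theorems on minimal models and generalized abundance.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth complex projective variety of dimension $n$. Chow groups are taken with rational coefficients. The \emph{nilpotence conjecture} asserts that every homologically trivial element of the ring of correspondences $\CH^n(X\times X)$ is nilpotent. It follows from the conjectures of Bloch and Beilinson, see \cite{Ja}. It is known for algebraically trivial correspondences \cite{Voe,Vo1}, and for varieties with finite-dimensional motive, such as those dominated by products of curves \cite{Ki}.

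Now let $f\in\Aut(X)$ have zero topological entropy, and let $\Gamma_f$ be its graph. The action of $f$ on cohomology is quasi-unipotent, so the correspondence $(\Gamma_{f^m}-\Delta_X)^N$ is homologically trivial for suitable $m,N\ge1$. The nilpotence conjecture therefore predicts that $f$ is quasi-unipotent on Chow groups as well. The results just quoted give this when an iterate of $f$ lies in $\Aut^0(X)$, or when the motive of $X$ is finite-dimensional. We study the prediction without either assumption.

\subsection{Zero-cycles}

The action of automorphisms on $\CH_0(X)$ has mostly been studied one class of varieties at a time. Bloch \cite{Bl} proved that translations of abelian varieties act unipotently. Symplectic automorphisms of K3 surfaces act trivially when they have finite order \cite{Vo2,Huy} or preserve an elliptic fibration \cite{DL}. See \cite{LYZ,CL} for further results on K3 surfaces and on manifolds of K3$^{[n]}$-type. Our first result asserts unipotency rather than triviality, but it applies to every variety. Set
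$$e(n):=\big\lfloor (n+1)^2/4\big\rfloor=\max_{p\in\mathbb Z}\,p\,(n+1-p).$$

\begin{theorem}\label{t:zero}
Let $f$ be a zero entropy automorphism of a smooth complex projective variety $X$ of dimension $n\ge1$. Then there is an integer $m\ge1$ such that
$$(f^m_*-\Id)^{e(n)+1}=0\quad\text{on }\CH_0(X).$$
Here $n$ may be replaced by the dimension of the base of the maximal rationally connected fibration of $X$. The exponent $e(n)+1$ is optimal for every $n$.
\end{theorem}

For divisor classes, the corresponding optimal exponent is $2n-1$, by a theorem of Dinh, Lin, Oguiso and Zhang \cite{DLOZ}. There quasi-unipotency is known beforehand, and the problem is to find the exponent. On $\CH_0(X)$, which usually has infinite dimension, it is not clear a priori that $f_*$ satisfies any polynomial equation.

\subsection{Cycles of all dimensions}

\begin{theorem}\label{t:motive}
Let $X$ be a smooth complex projective variety of dimension $n$. Assume that $X$ is not uniruled, or that $n\le3$. Then $f\in\Aut(X)$ has zero entropy if and only if there are $m,N\ge1$ such that
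\begin{equation}\label{e:corr}
(\Gamma_{f^m}-\Delta_X)^N=0\quad\text{in }\CH^n(X\times X).
\end{equation}
\end{theorem}

When \eqref{e:corr} holds, every element of the algebra $\Q[\Gamma_{f^m}]$ is invertible or nilpotent. So the nilpotence conjecture holds in this algebra. There is also a consequence for groups.

\begin{corollary}\label{c:group}
Let $X$ be a smooth complex projective variety which is not uniruled. Let $G\subset\Aut(X)$ be a finitely generated subgroup whose elements have zero entropy. Then the graphs $\Gamma_g$ with $g\in G$ span a finite-dimensional subspace of $\CH(X\times X)$.
\end{corollary}

We do not prove \eqref{e:corr} for all uniruled varieties of dimension at least $4$; see Question~\ref{q:uniruled}.

\subsection{Polarized towers}

Theorem~\ref{t:motive} rests on a criterion in which uniruledness plays no role. Let $p:X\to Y$ be a surjective morphism of projective varieties, equivariant for automorphisms which we both denote by $f$. We call $p$ \emph{polarized} if there are an ample divisor $H$ on $X$ and an integer $m\ge1$ such that
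$$\big((f^m)^*H-H\big)\cdot C=0\quad\text{for every curve $C$ contracted by }p.$$
The action on $Y$ may have infinite order. A \emph{polarized tower of length $s$} for $(X,f)$ is a sequence
$$X=X_s\to X_{s-1}\to\cdots\to X_0=\{\text{point}\}$$
of morphisms which are equivariant and polarized for some iterate of $f$.

\begin{theorem}\label{t:tower}
Let $f$ be an automorphism of a smooth complex projective variety $X$. Assume that there is a surjective morphism $X'\to X$ of projective varieties, equivariant for an iterate of $f$, such that $X'$ has a polarized tower. Then \eqref{e:corr} holds for some $m,N\ge1$.
\end{theorem}

The main difficulty is to control the cycles supported on degenerate fibers, about which little is known. We avoid describing these fibers. Polarized towers pass to invariant subvarieties, finite covers and resolutions. This allows an induction which reduces the problem to torsors under algebraic groups.

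Theorem~\ref{t:tower} is proved in \S\ref{s:U} and \S\ref{s:tower}, without the minimal model program. In \S\ref{s:nonuni} we construct polarized towers for non-uniruled varieties. That step, and with it Theorems~\ref{t:zero} and~\ref{t:motive}, depends on the two recent preprints \cite{O1,O2}, whose results are stated in Theorem~\ref{t:mmp}. Zero-cycles are treated in \S\ref{s:zero} and optimality in \S\ref{s:examples}.

\subsection*{Terminology and Notation}

Schemes are quasi-projective and varieties are integral. The ground field $k$ is always abstractly isomorphic to $\C$. So is the algebraic closure of a finitely generated extension of $k$, hence results on complex varieties apply to geometric generic fibers. A \emph{rational fibration} is a dominant rational map with geometrically integral generic fiber.

We write $\CH(V)$ for the sum of the rational Chow groups of $V$, and refer to \cite{Fu} for their basic properties. The maps on Chow groups induced by field extensions are injective. Resolutions of singularities are functorial \cite{Ko}, so they are compositions of blow-ups with centers invariant under all automorphisms.

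An automorphism of a projective variety has \emph{zero entropy} if it is quasi-unipotent on the space $N^1$ of numerical divisor classes. Equivalently, its first dynamical degree is $1$. For smooth complex varieties this agrees with the topological notion, by Gromov--Yomdin's theorem. Zero entropy passes to invariant subvarieties and to extensions of the ground field. Given an equivariant dominant rational map $X\dto Y$, it passes from $X$ to $Y$, and also from $Y$ to $X$ if the map is generically finite \cite{DN}.

\section{Quasi-unipotent actions on Chow groups}\label{s:U}

\subsection{Reduction to the fibers}

Let $f$ be an automorphism of a $k$-scheme $V$. We say that $V$ has \emph{property} (U) if there are $m,N\ge1$ such that
$$(f^m_*-\Id)^N\,\CH(V_L)=0\quad\text{for every field extension }L/k.$$
It is enough to consider algebraically closed $L$. The property is unchanged when $f$ is replaced by an iterate.

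\begin{lemma}\label{l:basic}\hfill
\begin{enumerate}
\item If $V'\to V$ is equivariant, proper and surjective, and $V'$ has {\rm (U)}, then so does $V$.
\item Let $W\subset V$ be closed and invariant. If $V$ has {\rm (U)}, then so does $V\setminus W$. If $W$ and $V\setminus W$ have {\rm (U)}, then so does $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) the push-forward is surjective. Part (2) follows from the localization sequence.
\end{proof}

The next lemma is a standard argument from the proofs of Rost nilpotence; compare \cite{VZ}.

\begin{lemma}\label{l:fibers}
Let $q:V\to S$ be a morphism over a field, and let $d=\dim S$. Let $\theta_0,\dots,\theta_d$ be $\Q$-linear combinations of automorphisms of $V$ over $S$. Assume that each $\theta_i$ kills the Chow groups of all geometric fibers of $q$. Then $\theta_0\cdots\theta_d$ kills $\CH(V)$.
\end{lemma}

\begin{proof}
Let $F_j\subset\CH(V)$ be spanned by the subvarieties whose image in $S$ has dimension at most $j$. Let $Z$ be such a subvariety, $T$ the closure of $q(Z)$, and $\eta$ the generic point of $T$. The cycle $\theta_i[Z]$ on $q^{-1}(T)$ vanishes in $\CH(V_{\bar\eta})$, hence in $\CH(V_\eta)$. So it is rationally equivalent to a cycle lying over a proper closed subset of $T$. Thus $\theta_iF_j\subset F_{j-1}$. We conclude because $F_d=\CH(V)$ and $F_{-1}=0$.
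\end{proof}

\begin{corollary}\label{c:fibers}\hfill
\begin{enumerate}
\item Let $q:V\to S$ satisfy $q\circ f=q$. If a single operator $(f_*^m-\Id)^N$ kills the Chow groups of all geometric fibers of $q$, over all algebraically closed extensions of $k$, then $V$ has {\rm (U)}. In particular, if $(W,f)$ has {\rm (U)}, then so does $(W\times S,f\times\Id)$.
\item A smooth projective scheme $X$ of pure dimension $n$ has {\rm (U)} if and only if \eqref{e:corr} holds for some $m,N$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), apply Lemma~\ref{l:fibers} to $V_L\to S_L$. If $X$ has (U), then so does $(X\times X,\Id\times f)$. We obtain \eqref{e:corr} since $(\Id\times f^j)_*\Delta_X=\Gamma_{f^j}$. The converse is clear.
\end{proof}

\subsection{Torsors}

Let $A$ be an abelian variety of dimension $g$ over an algebraically closed field. The Pontryagin product makes $\CH_0(A)$ a ring with unit $[0]$. Let $I$ be the ideal of cycles of degree $0$. Bloch's theorem \cite{Bl} says that
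\begin{equation}\label{e:bloch}
I^{g+1}=0.
\end{equation}
If $a$ is a torsion point, then $[a]$ is unipotent and of finite order, so $[a]=[0]$. When $A$ acts on a scheme $W$, the action map $\mu:A\times W\to W$ is proper, and $a$ acts on $\CH(W)$ by $z\mapsto\mu_*([a]\times z)$. Hence \emph{torsion points of $A$ act trivially on $\CH(W)$}.

\begin{lemma}\label{l:skew}
Assume that $(V,f)$ has {\rm (U)}. Let $s:V\to A$ be a morphism to an abelian variety. Then $V\times A$ has {\rm (U)} for the automorphism $h(v,a)=(f(v),a+s(v))$.
\end{lemma}

\begin{proof}
Fix an algebraically closed $L\supset k$ and let $g=\dim A$. For a morphism $t:V_L\to A_L$, put $\tau_t(v,a)=(v,a+t(v))$. Let $F^i\subset\CH((V\times A)_L)$ be the sum of the images of all products of $i$ operators of the form $\tau_{t*}-\Id$.

On each geometric fiber of $(V\times A)_L\to V_L$, a product of $g+1$ such operators is the Pontryagin product with an element of $I^{g+1}=0$. By Lemma~\ref{l:fibers}, we get $F^c=0$ for $c=(g+1)(\dim V+1)$.

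The automorphism $f\times\Id$ normalizes the group of the $\tau_t$, so it preserves each $F^i$. Since $h=(f\times\Id)\circ\tau_s$, the maps $h$ and $f\times\Id$ act in the same way on $F^i/F^{i+1}$. By Corollary~\ref{c:fibers}(1), some operator $(h^m_*-\Id)^N$, independent of $L$, kills these quotients. Its $c$-th power kills $\CH((V\times A)_L)$.
\end{proof}

\begin{proposition}\label{p:torsor}
Let $G$ be a connected algebraic group, and let $\pi:Q\to V$ be a $G$-torsor, where $Q$ and $V$ are smooth varieties. Let $f$ be an automorphism of $Q$ commuting with $G$. Then $Q$ has {\rm (U)} if and only if $V$ has {\rm (U)}.
\end{proposition}

\begin{proof}
Let $G_\aff$ be the largest connected affine subgroup of $G$, so that $G/G_\aff$ is an abelian variety. By the theorem of Nishi and Matsumura \cite[Theorem 2]{Br}, there is a $G$-equivariant morphism $\psi:Q\to A:=G/R$, where $R$ contains $G_\aff$ with finite index. The morphism
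$$(\pi,\psi):Q\to V\times A$$
is an $R$-torsor, as one sees after trivializing $\pi$. So $f$ descends to $V\times A$. There it commutes with translations, hence has the form considered in Lemma~\ref{l:skew}. By that lemma and Lemma~\ref{l:basic}(1), $V$ has (U) if and only if $V\times A$ does. It remains to compare $Q$ with $V\times A$. The assertions on Chow groups below hold over every algebraically closed $L\supset k$.

Assume that $V\times A$ has (U). It suffices to show that the pullback $\CH(V\times A)\to\CH(Q)$ is surjective. The quotient $Q_1:=Q/G_\aff$ is a finite \'etale Galois cover of $V\times A$. Its Galois group consists of torsion points of the abelian variety $G/G_\aff$, which acts on $Q_1$. So the Galois group acts trivially on $\CH(Q_1)$, and $\CH(V\times A)\to\CH(Q_1)$ is bijective.

Next, the rational Chow group of a connected affine algebraic group is spanned by the fundamental class \cite{Gr}. Hence so is that of each fiber of $Q\to Q_1$. Let $Z\subset Q$ be a subvariety dominating a subvariety $T\subset Q_1$. Then $[Z]$ is the sum of a multiple of the pullback of $[T]$ and a cycle lying over a proper closed subset of $T$. By induction on $\dim T$, the map $\CH(Q_1)\to\CH(Q)$ is surjective.

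Conversely, assume that $Q$ has (U). We use Totaro's approximation of classifying spaces \cite{To}. Since $R$ is affine, it has a representation $E$ with an invariant open subset $E^\circ$ such that $E^\circ\to E^\circ/R$ is a torsor over a quasi-projective variety, and $E\setminus E^\circ$ has codimension greater than $\dim(V\times A)$. Let $f$ act trivially on $E$, and set
$$W:=(Q\times E^\circ)/R.$$
The projection $W\to E^\circ/R$ is $f$-invariant, and its geometric fibers are equivariantly isomorphic to base changes of $Q$. So $W$ has (U) by Corollary~\ref{c:fibers}(1). On the other hand, $W$ is open in the vector bundle $(Q\times E)/R$ over $V\times A$, with complement of codimension greater than $\dim(V\times A)$. Therefore $\CH(V\times A)\to\CH(W)$ is injective, and $V\times A$ has (U).
\end{proof}

\section{Polarized towers and consequences}\label{s:tower}

\subsection{Stability properties}

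\begin{lemma}\label{l:stable}
Assume that $(X,f)$ has a polarized tower of length $s$. Then so do:
\begin{enumerate}
\item every subvariety of $X$ invariant under an iterate of $f$;
\item every variety $X'$ with an equivariant morphism $\rho:X'\to X$ which is finite and surjective, or is the blow-up of an invariant ideal, and in particular the resolution of $X$;
\item the base change of $X$ to a larger ground field.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), take the images of the subvariety in the $X_i$ and restrict the polarizations. For (2), we may assume that $s\ge1$. There is a $\rho$-ample divisor $E$ with $f^*E\sim E$. If $H$ polarizes $X\to X_{s-1}$, then $a\rho^*H+E$ polarizes $X'\to X_{s-1}$ for $a\gg0$. Part (3) holds because relative numerical triviality is preserved by field extensions.
\end{proof}

\subsection{Quasi-unipotency along a tower: proof of Theorem~\ref{t:tower}}

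By Lemma~\ref{l:basic}(1) and Corollary~\ref{c:fibers}(2), the theorem follows from the next statement.

\begin{proposition}\label{p:tower}
Every projective variety $X$ with a polarized tower has {\rm (U)}.
\end{proposition}

\begin{proof}
We argue by induction on the length $s$, and for fixed $s$ by induction on $\dim X$, over all ground fields at once. The case $s=0$ is trivial, so let $s\ge1$. By Lemmas~\ref{l:stable}(2) and~\ref{l:basic}(1), we may assume that $X$ is smooth. By Lemma~\ref{l:stable}(1) and induction, every proper invariant closed subset of $X$ has (U). We replace $f$ by iterates freely.

\medskip\noindent
\textbf{Case 1: some iterate of $f$ fixes a non-constant rational function on $X$.}
Blow up the intersection of its divisors of zeros and poles, and resolve. We may then assume that the function is a morphism $q:X\to\PP^1$ with $q\circ f=q$.

The geometric generic fiber of $q$ is smooth. Its components are periodic subvarieties of a base change of $X$, of smaller dimension. So it has (U) by Lemma~\ref{l:stable} and induction. By Corollary~\ref{c:fibers}(2), it satisfies an identity \eqref{e:corr}. This identity specializes to all smooth fibers, with the same $m$ and $N$. The finitely many singular fibers have (U) by induction. Corollary~\ref{c:fibers}(1) now applies.

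\medskip\noindent
\textbf{Case 2: no iterate of $f$ fixes a non-constant rational function on $X$.}
Let $p:X\to Y$ be the Stein factorization of $X\to X_{s-1}$. By Lemma~\ref{l:stable}(2), $Y$ has a polarized tower of length $s-1$. We may assume that $f^*H-H$ is numerically trivial on the fibers of $p$, with $H$ ample. Let $Y^\circ$ be the largest smooth open subset of $Y$ over which $p$ is smooth. It is dense and invariant. By the theorem of Amerik and Campana \cite{AC}, there is a point $y_0\in Y^\circ$ with Zariski dense orbit. Put $F:=X_{y_0}$.

Let $P$ be the reduced scheme of pairs $(y,\iota)$, where $y\in Y^\circ$ and $\iota:F\to X_y$ is an isomorphism with $\iota^*H\equiv H|_F$. The graphs of these isomorphisms have a fixed Hilbert polynomial, so $P$ is quasi-projective. The automorphisms of $F$ preserving the numerical class of $H|_F$ form an algebraic group $G$, which acts simply transitively on the non-empty fibers of $P\to Y^\circ$. The formula
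$$f(y,\iota)=(f(y),f\circ\iota)$$
defines an automorphism of $P$ commuting with $G$.

The image of $P$ contains the orbit of $y_0$, so $P\to Y^\circ$ is dominant. By generic smoothness, the locus $P'\subset P$ where this morphism is smooth is non-empty. It is stable under $G$ and $f$, and its image $Y'\subset Y^\circ$ is open and invariant. The map $G\times P'\to P'\times_{Y'}P'$ is a bijective morphism between smooth schemes of the same pure dimension, hence an isomorphism. Thus $P'\to Y'$ is a $G$-torsor.

Let $Q$ be a connected component of $P'$; we may assume that $f(Q)=Q$. Then $V:=Q/G^0$ is finite and \'etale over $Y'$. It is an invariant open subset of the normalization of $Y$ in $k(V)$, which has a polarized tower of length $s-1$. So $V$ has (U) by induction and Lemma~\ref{l:basic}(2). By Proposition~\ref{p:torsor}, $Q$ has (U), and hence so does $(Q\times F,f\times\Id)$. The evaluation map
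$$Q\times F\to X\times_YV,\qquad(\iota,z)\mapsto\big(\iota(z),\ \iota\bmod G^0\big)$$
is an $f$-equivariant $G^0$-torsor between smooth varieties. By the other implication of Proposition~\ref{p:torsor}, $X\times_YV$ has (U). This variety is finite and surjective over $p^{-1}(Y')$, so $p^{-1}(Y')$ has (U). Its complement in $X$ is a proper invariant closed subset, and we conclude by Lemma~\ref{l:basic}(2).
\end{proof}

\section{Non-uniruled varieties}\label{s:nonuni}

This section supplies the invariant fibrations that we need. Their prototypes are the genus one fibrations of Gizatullin \cite{Gi}, and the Lagrangian fibrations preserved by parabolic automorphisms of hyperk\"ahler manifolds \cite{LB,AV}.

\subsection{Equivariant models and minimal models}

The following construction is standard.

\begin{lemma}\label{l:hilb}
Let $f$ be an automorphism of a projective variety $X$ which permutes the fibers of a rational fibration $X\dto Y'$. Then there are a projective model $Y$ of $Y'$ on which $f$ induces an automorphism, an equivariant birational morphism $\widetilde X\to X$, and a flat equivariant morphism $\widetilde X\to Y$ inducing the given fibration.
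\end{lemma}

\begin{proof}
The closures of the general fibers define a generically injective rational map from $Y'$ to the Hilbert scheme of $X$. Let $Y$ be the closure of its image. The automorphism $f$ acts on the Hilbert scheme and preserves $Y$. The universal family $\widetilde X\to Y$ is flat with integral generic fiber. So $\widetilde X$ is a variety, and it is birational to $X$.
\end{proof}

We use the following results.

\begin{theorem}\label{t:mmp}
Over $\C$, the following assertions hold.
\begin{enumerate}
\item {\rm \cite{O1}} A projective generalized log canonical $\Q$-pair with pseudo-effective adjoint divisor has a minimal model, with the same nef b-divisor.
\item {\rm \cite{O2}} Let $(Z,B)$ be a projective klt $\Q$-pair with $K_Z+B$ pseudo-effective. Let $M$ be a nef $\Q$-Cartier divisor such that $K_Z+B+M$ is nef. Then $K_Z+B+M$ is numerically equivalent to a semiample $\Q$-divisor.
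\item {\rm \cite{LB}} Let $Z\dto B$ be a rational fibration of smooth projective varieties with $\kappa(Z)\ge0$. Suppose that a birational self-map of $Z$ induces an automorphism of $B$ which preserves the isomorphism class of a big line bundle. Then this automorphism has finite order.
\end{enumerate}
\end{theorem}

A non-uniruled smooth projective variety has pseudo-effective canonical class \cite{BDPW}. By (1) and (2), it has a minimal model whose canonical class is numerically semiample, hence semiample \cite{CKP}. By \cite{BCHM}, we may take this model terminal and $\Q$-factorial. Its birational self-maps are then isomorphisms in codimension one.

\subsection{Fibrations by abelian varieties}

\begin{proposition}\label{p:abelian}
Let $f$ be a zero entropy automorphism of a smooth projective non-uniruled variety $F$. Assume that no iterate of $f$ fixes a non-constant rational function. Then $F$ is birational to an abelian variety.
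\end{proposition}

\begin{proof}
The pluricanonical representations of $\Aut(F)$ have finite image \cite[Theorem 14.10]{Ue}. So $\kappa(F)=0$, and a minimal model $F_{\min}$ has torsion canonical class. By Kawamata \cite[Theorem 8.3]{Ka}, its Albanese map becomes a product after a finite \'etale base change. Repeating this on the fiber, we obtain a finite \'etale cover
$$A\times Z\to F_{\min},$$
where $A$ is an abelian variety and $Z$ is terminal with $K_Z\sim_\Q0$ and $q(Z)=0$.

This cover corresponds to a finite \'etale cover $\widetilde F\to F$. Since $\pi_1(F)$ has finitely many subgroups of each index, an iterate of $f$ lifts to $\widetilde F$. The lift still satisfies our assumptions. Indeed, the minimal polynomial over $k(F)$ of an invariant function has invariant coefficients. We first show that $Z$ is a point. For this we may replace $Z$ by a small $\Q$-factorialization.

\medskip\noindent
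\textbf{Step 1: the lift is a product.}
It preserves the Albanese map, so it has the form $(a,z)\mapsto(\alpha(a),\varphi_a(z))$, with $\varphi_a$ birational for general $a$. Fix an ample divisor $H_Z$ on $Z$. The divisor class group of $Z$ is countable because $q(Z)=0$. Hence the class of $\varphi_a^*H_Z$ is constant for $a$ in a Zariski dense subset of $A$. For $a,b$ in this subset, $\varphi_a\varphi_b^{-1}$ belongs to the linear algebraic group $\Aut(Z,H_Z)$. This group is finite since $Z$ is not uniruled. So $\varphi_a$ is constant on a Zariski dense subset, and $\varphi_a=\varphi$ does not depend on $a$.

\medskip\noindent
\textbf{Step 2: $Z$ is a point.}
Assume that $\dim Z>0$. By Lemma~\ref{l:hilb} applied to $\widetilde F\dto Z$, the map $\varphi$ is a zero entropy automorphism of a smooth projective model $Z_1$ of $Z$. We may assume that it is unipotent on $N^1(Z_1)$. As for the first term of a quasi-nef sequence in \cite{DLOZ}, we look for an invariant nef class. Take $H$ ample on $Z_1$, and let $l\ge0$ be the largest integer with
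$$D:=(\varphi^*-\Id)^lH\not\equiv0.$$
The class of $D$ is the limit of $l!\,j^{-l}(\varphi^j)^*H$ as $j\to\infty$, so $D$ is nef. Also $\varphi^*D\equiv D$. As $q(Z_1)=0$, we may replace $D$ by a multiple and assume that $\varphi^*D\sim D$.

Regard $D$ as a nef b-divisor, with trace $D_Z$ on $Z$. For small rational $\varepsilon>0$, the generalized pair on $Z$ with zero boundary and nef part $\varepsilon D$ is generalized klt. Its adjoint divisor is $\Q$-linearly equivalent to $\varepsilon D_Z$, which is pseudo-effective. Let $Z'$ be a minimal model given by Theorem~\ref{t:mmp}(1). Since the pair is generalized klt, $Z\dto Z'$ extracts no divisor. Hence $K_{Z'}\sim_\Q0$, the variety $Z'$ is klt, and $D_{Z'}$ is nef. By Theorem~\ref{t:mmp}(2) and $q(Z')=0$, the divisor $D_{Z'}$ is semiample. By the negativity lemma, its pullback to a common resolution is at least that of $D$, so $D_{Z'}\not\equiv0$.

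For sufficiently divisible $r$, the divisors $rD_Z$ and $rD_{Z'}$ have the same sections. They define a rational fibration $Z\dto B$ with $\dim B>0$. Since $\varphi$ is an isomorphism in codimension one on $Z$, we have $\varphi^*D_Z\sim D_Z$. So $\varphi$ acts on $B$ by a projective linear transformation. By Theorem~\ref{t:mmp}(3), applied to the resolution of $B$, this action has finite order. Thus an iterate of the lift fixes a non-constant rational function, a contradiction.

\medskip\noindent
\textbf{Step 3: conclusion.}
Passing to a Galois closure, we now have $F_{\min}=A/G$ with $A$ an abelian variety and $G$ finite. An iterate of $f$ lifts to an automorphism $x\mapsto ux+a$ of $A$ which normalizes $G$. After a further iteration, it commutes with $G$ and $u$ is unipotent. It induces the translation by $\bar a$ on $\bar A:=A/(u-1)A$. Since there is no non-constant invariant function, $\bar a$ generates a Zariski dense subgroup of $\bar A$.

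Let $x\mapsto\gamma x+c$ be an element of $G$. The commutation gives $\gamma u=u\gamma$ and $(\gamma-1)a=(u-1)c$. So $\gamma$ acts on $\bar A$ and fixes $\bar a$, hence it acts trivially. This means that $(\gamma-1)A\subset(u-1)A$, and therefore $(\gamma-1)^jA\subset(u-1)^jA$ for all $j$. Thus $\gamma$ is unipotent and of finite order, so $\gamma=1$. The group $G$ consists of translations, and $F_{\min}$ is an abelian variety.
\end{proof}

\begin{corollary}\label{c:fibration}
Let $f$ be a zero entropy automorphism of a smooth projective non-uniruled variety $X$. After replacing $f$ by an iterate, there is a rational fibration $q:X\dto B$ with $q\circ f=q$, whose geometric generic fiber is birational to an abelian variety, possibly of dimension $0$.
\end{corollary}

\begin{proof}
The rational functions with finite $f$-orbit form a subfield $K$ which is algebraically closed in $k(X)$. It is finitely generated over $k$, so we may assume that $f$ fixes it pointwise. Let $B$ be a projective model of $K$, and resolve the graph of $X\dto B$. The geometric generic fiber is smooth, projective and non-uniruled, and $f$ acts on it with zero entropy. Its function field is $k(X)\otimes_K\bar K$, in which the elements fixed by any iterate of $f$ are exactly those of $\bar K$. We conclude by Proposition~\ref{p:abelian}.
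\end{proof}

\subsection{Construction of towers: the non-uniruled case of Theorem~\ref{t:motive}}

\begin{proposition}\label{p:construct}
Let $f$ be a zero entropy automorphism of a projective variety $X$. Let $q:X\dto B$ be a rational fibration with $q\circ f=q$, whose geometric generic fiber is birational to an abelian variety. Then there is a birational morphism $X'\to X$, equivariant for an iterate of $f$, such that $X'$ has a polarized tower.
\end{proposition}

\begin{proof}
We use induction on the relative dimension of $q$. If it is $0$, then $f=\Id$ and there is nothing to prove.

Otherwise, the Albanese map identifies the generic fiber birationally with a torsor $T$ under a non-zero abelian variety $A$ over $k(B)$. The map $f$ acts on $T$ with zero entropy, so we may assume that its linear part $u\in\Aut(A)$ is unipotent. Let $A_1\ne0$ be the identity component of $\ker(u-1)$, and let $d=\dim A_1$. The quotient $T\to T/A_1$ defines a rational fibration of $X$ whose fibers are permuted by $f$. Let $p:\widetilde X\to Y$ be its flat model from Lemma~\ref{l:hilb}. We may assume that $f$ is unipotent on $N^1(\widetilde X)$.

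We claim that $p$ is polarized by any ample divisor $H$. Let $H_T$ be ample on $T$. Since $u$ is the identity on $A_1$, the divisors $(f^j)^*H_T$ and $H_T$ are numerically equivalent on the fibers of $T\to T/A_1$. Choose $c>0$ such that $cH_T-H$ is big on a common model of the generic fibers of $p$ and $T\to T/A_1$. Applying $f^j$, we see that $c\,(f^j)^*H_T-(f^j)^*H$ is big on a suitable model of the same generic fiber. Computing intersection numbers of nef divisors on that fiber gives
$$\big((f^j)^*H\cdot H^{d-1}\big)\le c^d\big((f^j)^*H_T\cdot H_T^{d-1}\big)=c^d\big(H_T^d\big).$$
By flatness, the same bound holds on every irreducible component $W$ of every fiber of $p$. The nef classes $(f^j)^*H|_W$ thus have bounded degree, so they are bounded in $N^1(W)$. They also depend polynomially on $j$, hence they are constant. This proves the claim.

The generic fiber of $Y\dto B$ is birational to $T/A_1$. By induction, there is a birational morphism $Y'\to Y$, equivariant for an iterate, such that $Y'$ has a polarized tower. By flatness $X':=\widetilde X\times_YY'$ is a variety. The morphism $X'\to Y'$ is polarized by the sum of the pullbacks of $H$ and of an ample divisor on $Y'$.
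\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:motive} (for $n\le3$, see \S\ref{ss:three})]
The identity \eqref{e:corr} makes $f$ quasi-unipotent on $N^1(X)$, so it implies zero entropy for any $X$. If $X$ is not uniruled, the converse follows from Corollary~\ref{c:fibration}, Proposition~\ref{p:construct} and Theorem~\ref{t:tower}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:group}]
Since $X$ is not uniruled, $A:=\Aut^0(X)$ is an abelian variety. We may replace $G$ by a subgroup of finite index. By \cite[Proposition 2.6]{DLOZ}, we may then assume that $G/(G\cap A)$ is nilpotent, hence polycyclic and finitely presented. So $G\cap A$ is the normal closure of finitely many elements. It lies in the $\operatorname{End}(A)$-module that they generate, which is a finitely generated abelian group.

Thus $G$ is polycyclic, and $G=\langle g_1\rangle\cdots\langle g_r\rangle$ for suitable $g_i\in G$. By Theorem~\ref{t:motive}, the graphs of the elements of each $\langle g_i\rangle$ span a finite-dimensional space. The product of these spaces contains all $\Gamma_g$.
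\end{proof}

\section{Zero-cycles}\label{s:zero}

\subsection{Affine maps of abelian varieties}

\begin{proposition}\label{p:affine}
Let $A$ be an abelian variety of dimension $g$ over an algebraically closed field of characteristic $0$. Let $f(x)=ux+a$ with $u$ unipotent. Then for every $x\in A$, the map $j\mapsto[f^j(x)]\in\CH_0(A)$ is polynomial of degree at most $e(g)$. In particular, $(f_*-\Id)^{e(g)+1}=0$ on $\CH_0(A)$.
\end{proposition}

\begin{proof}
Isogenies induce isomorphisms on $\CH_0$, because torsion translations act trivially. The category of abelian varieties up to isogeny is semisimple, so $u-1$ has a Jordan form. We may therefore assume that $A=\prod_iB_i^{r_i}$, with $u-1$ acting on each factor by the shift $(x_1,\dots,x_r)\mapsto(0,x_1,\dots,x_{r-1})$. Conjugating $f$ by a translation changes $a$ by an arbitrary element of $(u-1)A$. So we may assume that, in each factor, only the first coordinate of $a$ is non-zero.

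The degree of an exterior product of polynomial maps is at most the sum of their degrees. The function $e$ is superadditive, since $e(0)=0$ and $e(r+1)-e(r)=\lfloor r/2\rfloor+1$ is non-decreasing. It thus suffices to prove the bound $b\,e(r)$ when $A=B^r$, $\dim B=b$, and
\begin{equation}\label{e:block}
f(x_1,\dots,x_r)=(x_1+x_0,\ x_2+x_1,\ \dots,\ x_r+x_{r-1})
\end{equation}
for some $x_0\in B$. Write $\mathbf x=(x_0,\dots,x_r)\in B^{r+1}$. Then
\begin{equation}\label{e:Mj}
f^j(x_1,\dots,x_r)=M_j\mathbf x,\qquad M_j:=\left(\binom{j}{i-l}\right)_{1\le i\le r,\ 0\le l\le r}.
\end{equation}

For an integer matrix $M$ of size $r\times(r+1)$, set $\Phi(M):=[M\mathbf x]\in\CH_0(B^r)$. In the Pontryagin ring $\CH_0(B)$, we have
$$[c_0x_0+\cdots+c_rx_r]=\prod_l(1+\xi_l)^{c_l},\qquad\xi_l:=[x_l]-[0].$$
By \eqref{e:bloch}, this is a polynomial of total degree at most $b$ in $(c_0,\dots,c_r)$. So $\Phi$ is polynomial, of degree at most $b$ in each row of $M$. Moreover, $\Phi(SM)=S_*\Phi(M)$ for every integer $r\times r$ matrix $S$. Let $\mathcal V$ be the space of polynomials $\ell\circ\Phi$, where $\ell$ runs over the linear forms on $\CH_0(B^r)$. By Zariski density, $\mathcal V$ is stable under the left action of $\GL_r$.

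We claim that every element of $\mathcal V$ is a linear combination of products of at most $b$ minors of $M$. We use Cauchy's decomposition $\bigoplus_\lambda\mathcal P_\lambda$ of the ring of polynomials in $M$; see \cite{DEP}. Here $\lambda=(\lambda_1\ge\dots\ge\lambda_r\ge0)$, and the $\mathcal P_\lambda$ are the isotypic components for $\GL_r$. Each $\mathcal P_\lambda$ is irreducible for $\GL_r\times\GL_{r+1}$ and contains a product of $\lambda_1$ minors. By the Cauchy--Binet formula, it lies in the span of the products of $\lambda_1$ minors. Now $\mathcal V=\bigoplus_\lambda(\mathcal V\cap\mathcal P_\lambda)$. A non-zero summand contains an extremal weight vector, which has degree $\lambda_1$ in one of the rows. Hence $\lambda_1\le b$, and the claim follows.

The $(i,l)$ entry of $M_j$ has degree $i-l$ in $j$, and vanishes if $i<l$. So a $p\times p$ minor of $M_j$ has degree at most
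$$\big(r+(r-1)+\cdots+(r-p+1)\big)-\big(0+1+\cdots+(p-1)\big)=p\,(r+1-p)\le e(r).$$
By the claim, $\Phi(M_j)$ has degree at most $b\,e(r)$.
\end{proof}

\subsection{The order of unipotency: proof of Theorem~\ref{t:zero}}

\begin{proof}[Proof of Theorem~\ref{t:zero} (optimality is shown in \S\ref{s:examples})]
Let $X\dto Y$ be the maximal rationally connected fibration. Its fibers are permuted by $f$. By Lemma~\ref{l:hilb} and resolution, we may assume that $Y$ is smooth and projective, and that $f$ acts on it as a zero entropy automorphism. The variety $Y$ is not uniruled \cite{GHS}. Since the general fiber is rationally connected, the equivariant push-forward $\CH_0(X)\to\CH_0(Y)$ is an isomorphism. As $e$ is non-decreasing, we may replace $X$ by $Y$.

Replace $f$ by an iterate, and take $q:X\dto B$ as in Corollary~\ref{c:fibration}. By the birational invariance of $\CH_0$, we may resolve the graph of $q$ and assume that $q$ is a morphism. Let $L$ be an algebraic closure of $\C(X)$, and let $\eta\in X(L)$ be the generic point. The fiber $F\subset X_L$ of $q$ through $\eta$ is smooth, invariant, and birational to an abelian variety of dimension $g\le\dim X$. After a further iteration, the linear part of $f$ on this abelian variety is unipotent. By Proposition~\ref{p:affine} and birational invariance,
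$$(f_*-\Id)^{e(g)+1}[\eta]=0\quad\text{in }\CH_0(F),\text{ hence in }\CH_0(X_L).$$
So the correspondence $(\Gamma_f-\Delta_X)^{e(g)+1}$ vanishes over the generic point of the first factor. It is therefore supported on $D\times X$ for some divisor $D$. Every zero-cycle can be moved off $D$, so this correspondence kills $\CH_0(X)$.
\end{proof}

\subsection{Threefolds: end of the proof of Theorem~\ref{t:motive}}\label{ss:three}

Let $f$ have zero entropy and let $n\le3$. By Lemma~\ref{l:basic}(1) and Corollary~\ref{c:fibers}(2), we may replace $(X,f)$ by $(X\times\PP^{3-n},f\times\Id)$ and assume that $n=3$.

Apply Theorem~\ref{t:zero} to $f$ and $f^{-1}$. We find $m,N$ such that $c:=(\Gamma_{f^m}-\Delta_X)^N$ is homologically trivial, and both $c$ and its transpose kill $\CH_0(X)$. By the argument of Bloch and Srinivas \cite{BS}, $c$ can be supported on $D\times X$, and also on $X\times D'$, for some divisors $D$ and $D'$. Let $i:S\to X$ and $i':S'\to X$ be resolutions of these divisors. Then $c=\alpha\circ i^*=i'_*\circ\beta$ for suitable correspondences $\alpha$ and $\beta$, so
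$$c^2=\alpha\circ(i^*\circ i'_*)\circ\beta.$$
The correspondence $i^*\circ i'_*=(i'\times i)^*\Delta_X$ is a one-cycle on $S'\times S$. It factors through the normalization $C$ of its support. Hence $c^2=v\circ w$, where $w$ is a correspondence from $X$ to $C$ and $v$ is one from $C$ to $X$.

Now $(w\circ v)^2=w\circ c^2\circ v$ is a homologically trivial divisor class on $C\times C$. It is algebraically trivial, hence nilpotent \cite{Voe,Vo1}. Since $c^{2j+2}=v\circ(w\circ v)^j\circ w$, the correspondence $c$ is nilpotent. \qed

\section{Explicit examples}\label{s:examples}

\subsection{Optimality of the exponent in Theorem~\ref{t:zero}}

Let $E$ be a complex elliptic curve and let $X=E^n$. For $x_0\in E$, let $f$ be the zero entropy automorphism \eqref{e:block}, with $B=E$ and $r=n$. Write $e=e(n)$.

\begin{proposition}
For a suitable $x_0\in E$, we have $(f_*^m-\Id)^{e}\ne0$ on $\CH_0(X)$ for every $m\ge1$.
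\end{proposition}

\begin{proof}
By Proposition~\ref{p:affine}, the polynomial $j\mapsto[M_j\mathbf x]$ has degree at most $e$ for every $\mathbf x\in E^{n+1}$. It suffices to find $\mathbf x$ for which the degree is exactly $e$, since then $j\mapsto[M_{mj}\mathbf x]$ has degree $e$ for all $m\ge1$.

Assume that there is no such $\mathbf x$. Then the correspondence
$$\Theta:=\sum_{j=0}^e(-1)^j\binom ej\,\Gamma_{M_j}$$
from $E^{n+1}$ to $E^n$ acts as zero on $\CH_0$. By the generalized Mumford theorem \cite{BS}, \cite[Chapter 10]{Vo3}, it acts as zero on holomorphic forms. The action of $M_j$ on $p$-forms is given by the $p\times p$ minors of $M_j$. These are polynomials of degree at most $e$ in $j$, so the vanishing forces all of them to have degree less than $e$.

Take $p=\lfloor(n+1)/2\rfloor$ and $q=n+1-p$. By \eqref{e:Mj}, the minor on the last $p$ rows and the first $p$ columns is
$$\det\left(\binom{j}{q+a-l}\right)_{0\le a,l\le p-1}.$$
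By the dual Jacobi--Trudi identity, for $j\ge q$ this is the dimension of the irreducible representation of $\GL_j$ attached to the rectangle with $q$ rows and $p$ columns. By the hook-content formula, it has degree $pq=e$ in $j$. This is a contradiction.
\end{proof}

\begin{remark}
In this example $(f^*-\Id)^{\lfloor n^2/4\rfloor+1}$ already kills all holomorphic forms on $X$. So the order of unipotency on zero-cycles can exceed the one on holomorphic forms. The excess comes from the translation part $x_0$, which is invisible in cohomology.
\end{remark}

\subsection{Uniruled examples}

Let $f$ be a zero entropy automorphism of a smooth projective non-uniruled variety $Y$. Let $X\to Y$ be an equivariant surjective morphism from a smooth projective variety, with an invariant relatively ample class. Examples are the flag bundles of $T_Y$ and their blow-ups along smooth invariant centers. If $Y'\to Y$ is the model given by Proposition~\ref{p:construct}, then the main component of $X\times_YY'$ has a polarized tower. So Theorem~\ref{t:tower} gives \eqref{e:corr} for $X$. The general case is left open here.

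\begin{question}\label{q:uniruled}
Does \eqref{e:corr} hold for every zero entropy automorphism of a smooth projective uniruled variety of dimension at least $4$?
\end{question}

\end{document}
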